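\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Bu}{\mathbf u}
\newcommand{\Bv}{\mathbf v}
\newcommand{\Bw}{\mathbf w}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\sX}{\mathsf X}
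\newcommand{\sY}{\mathsf Y}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\dep}{dp}
\DeclareMathOperator{\id}{id}

\title[Borcherds algebra actions for Coulomb branches]{Borcherds algebra actions on category $\cO$ for\\ Coulomb branches of arbitrary quivers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a quiver without edge loops, Kamnitzer, Webster, Weekes and Yacobi showed that restriction and induction at single vertices define a categorical Kac-Moody action on category $\cO$ for the quantized Coulomb branches. We remove the hypothesis on loops, and we determine the algebra generated by all of the parabolic restriction and induction functors.

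For every quiver and every flavour these functors are exact. On the Grothendieck group they generate a Borcherds algebra, whose simple roots come from Gelfand-Tsetlin modules of Gelfand-Kirillov dimension one. The Grothendieck group is the direct sum of the irreducible highest weight modules generated by the finite dimensional simple modules, and this decomposition counts the simple modules of each Gelfand-Kirillov dimension. We realize both the Lie algebra and its representation explicitly, using the Kac-Moody algebra of a covering quiver.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Categorical actions and Coulomb branches}
Let $\Gamma$ be a finite quiver with vertex set $I$, possibly with edge loops. Dimension vectors $\Bv,\Bw$ determine a gauge theory with
\[
G=\prod_i GL(v_i),\qquad N=\bigoplus_{i\to j}\Hom(\C^{v_i},\C^{v_j})\oplus\bigoplus_i\Hom(\C^{v_i},\C^{w_i}).
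\]
The Crawley-Boevey quiver $\Gamma^\Bw$ has one more vertex $\infty$, and $w_i$ new edges $i\to\infty$. A {\bf flavour} $\varphi$ attaches a number to each of its edges, and determines a quantized Coulomb branch $\cA_\varphi(\Bv,\Bw)$ \cite{BFN}. In Dynkin type this is a truncated shifted Yangian. We fix $\Bw$ and an integral flavour; other flavours are discussed in Remark \ref{rem:nonint}.

An integral Gelfand-Tsetlin weight $\gamma$ of dimension $\Bv$ is a tuple of multisets of integers, of sizes $v_i$. We write $\cW_\gamma(M)$ for the generalized weight space of a module $M$. Let $\cO(\Bv)$ be the integral part of category $\cO$ for $\cA_\varphi(\Bv,\Bw)$, with respect to the product of the determinants.

Kamnitzer, Webster, Weekes and Yacobi \cite{KWWY} constructed a parabolic restriction functor from modules over $\cA_\varphi(\Bu+\Bv,\Bw)$ to modules over $\cA_\varphi(\Bu,0)\otimes\cA_\varphi(\Bv,\Bw)$. Taking the $\gamma$-weight space in the first factor gives
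\[
\res_\gamma\colon\cO(\Bu+\Bv)\to\cO(\Bv),
\]
which has a left adjoint $\ind_\gamma$. When $\Bu$ is the unit vector $\alpha_i$, we write $\res_i$ and $\ind_i$. Their main result \cite[Theorem 1.4]{KWWY} says that if $\Gamma$ has no edge loops, then $\res_i$ and $\ind_i$ define a categorical action of the Kac-Moody algebra $\fg_\Gamma$.

\begin{Question}
What happens when $\Gamma$ has loops? Which algebra do all the functors $\res_\gamma,\ind_\gamma$ generate, and which representation is categorified?
\end{Question}

We answer these questions for every quiver. Put $|\Bv|=\sum v_i$ and
\[
(\alpha_i,\alpha_j)=2\delta_{ij}-\#\{i\to j\}-\#\{j\to i\}.
\]

\begin{Theorem}\label{th:A}
Let $\Gamma$ be any quiver.
\begin{enumerate}
\item The functors $\res_\gamma$ and $\ind_\gamma$ are exact for every $\gamma$. They come from an action on $\bigoplus_\Bv\cO(\Bv)$ of the monoidal category of projective modules over the unframed flavoured KLRW algebras.
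\item For every vertex $i$, the functors $\res_i$ and $\ind_i$ are biadjoint, and $\res_i\ind_j\cong\ind_j\res_i$ for $j\ne i$. On $\cO(\Bv)$, with $n=w_i-(\alpha_i,\Bv)$, we have
\[
\res_i\ind_i\cong\ind_i\res_i\oplus\id^{\oplus n}\ \ (n\ge0),\qquad
\ind_i\res_i\cong\res_i\ind_i\oplus\id^{\oplus -n}\ \ (n\le0).
\]
\end{enumerate}
\end{Theorem}

\subsection{The Lie algebra and its representation}
Call a simple integral Gelfand-Tsetlin module $L$ over $\cA_\varphi(\Bu,0)$ {\bf cuspidal} if it has Gelfand-Kirillov dimension $1$, and write $\Bu_L=\Bu$. Let $J$ be the set of pairs $j=(L,n)$ with $L$ cuspidal, where $n=1$ if $(\Bu_L,\Bu_L)\ne0$, and $n$ is any positive integer if $(\Bu_L,\Bu_L)=0$. Put $\Bu_j=n\Bu_L$ and $n_j=n$. For each vertex $i$ there is exactly one $j$ with $\Bu_j=\alpha_i$.

Consider the real Lie algebra with generators $e_j,f_j,h_j$ for $j\in J$, and relations
\begin{equation}\label{eq:rel}
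[h_j,h_k]=0,\quad [e_j,f_k]=\delta_{jk}h_j,\quad [h_j,e_k]=(\Bu_j,\Bu_k)e_k,\quad [h_j,f_k]=-(\Bu_j,\Bu_k)f_k.
\end{equation}
Let $\fg^\varphi=\fn^-\oplus\mathfrak h\oplus\fn^+$ be its quotient by the largest $\Z J$-graded ideal which meets the span of the $h_j$ trivially. It does not depend on the framing. Let $V(\Bv)$ be the irreducible module whose highest weight is $h_j\mapsto\Bu_j\cdot\Bw-(\Bu_j,\Bv)$. We give $V(\Bv)$ the bigrading in which the highest vector has degree $(\Bv,0)$ and $f_j$ has degree $(\Bu_j,n_j)$. Finally, let $K=\bigoplus_\Bv K_\R(\cO(\Bv))$.

\begin{Theorem}\label{th:B}
For every quiver and integral flavour, the following hold.
\begin{enumerate}
\item The matrix $((\Bu_j,\Bu_k))$ is a Borcherds-Cartan matrix, so $\fg^\varphi$ is a Borcherds algebra. Its real simple roots are the vertices without loops.
\item The Lie algebra $\fg^\varphi$ acts on $K$. The operators $[\ind_\gamma]$ span the image of $U(\fn^-)$, and the operators $[\res_\gamma]$ span the image of $U(\fn^+)$. If $\Bu_j=\alpha_i$, then $f_j=[\ind_i]$ and $e_j=[\res_i]$.
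\item The class of a finite dimensional simple module $L\in\cO(\Bv_L)$ generates a copy of $V(\Bv_L)$, and
\[
K=\bigoplus_{L\text{ finite dimensional simple}}V(\Bv_L).
\]
\item The number of simple objects of $\cO(\Bv)$ of Gelfand-Kirillov dimension $r$ is the dimension of the part of degree $(\Bv,r)$ of this direct sum.
\end{enumerate}
\end{Theorem}

The algebra $\fg^\varphi$ can be larger than $\fg_\Gamma$ even when there are no loops. Proposition \ref{prop:KM} says exactly when this happens.

\subsection{A covering quiver}
Put $\vartheta_e=\varphi_e-\frac12$. Let $\hat\Gamma$ be the quiver with vertex set $I\times\frac12\Z$, and with an edge $(i,m)\to(j,m-\vartheta_e)$ for each edge $e\colon i\to j$ of $\Gamma$ and each $m$. It has no loops. Let $\hat\fg$ be its Kac-Moody algebra, with lowering operators $\hat f_{i,m}\in\hat\fn^-$. Let $\hat V$ be the irreducible module of highest weight $\hat\lambda=\sum_{e\colon i\to\infty}\varpi_{(i,\vartheta_e)}$, with highest vector $\hat\one$ and positive definite contravariant form. Write $\hat V_\Bv$ for the sum of the weight spaces $\hat V_{\hat\lambda-\hat\Bv}$ with $\hat\Bv$ lying over $\Bv$; it is finite dimensional. For formal variables $t_{i,s}$, set
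\[
t^\gamma=\prod_i\prod_{s\in\gamma_i}t_{i,s},\qquad
g_k=\exp\Big(\sum_{i\in I,\,s\in\Z}t_{i,s}\,\hat f_{i,s-k}\Big)\quad(k\in\tfrac12\Z).
\]

\begin{Theorem}\label{th:C}
The Euler form on $K$ is positive definite. Furthermore:
\begin{enumerate}
\item There is an isometry $\Psi$ from $K$ onto the span of the coefficients of the vector $\cdots g_{-3/2}\,g_{-1}\,g_{-1/2}\hat\one$ in $\hat V$, such that
\[
\sum_\gamma\dim\cW_\gamma(M)\,t^\gamma=\big\langle\Psi[M],\ \cdots g_{-3/2}\,g_{-1}\,g_{-1/2}\hat\one\big\rangle.
\]
\item The Lie algebra $\fn^-$ is isomorphic to the span of the coefficients of $\log(\cdots g_{-1/2}\,g_0\,g_{1/2}\cdots)$ in the completion of $\hat\fn^-$, and $\Psi$ intertwines the two actions.
\item The category $\cO(\Bv)$ has at most $\dim\hat V_\Bv$ simple objects. Also $\dim\fn^-_\Bu\le\sum_{\hat\Bu}\dim\hat\fn^-_{\hat\Bu}$, where $\hat\Bu$ runs over the lifts of $\Bu$ modulo translation by $\frac12\Z$. These are equalities if the integers $2\varphi_e-1$ have a common divisor greater than $|\Bv|$, respectively $|\Bu|$.
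\end{enumerate}
\end{Theorem}

\begin{Remark}\label{rem:nonint}
By \cite[Lemmas 7.21 and 9.4]{KWWY}, arbitrary complex flavours and weights reduce to the integral case, for a locally finite quiver with vertex set $I\times\C/\Z$. Our proofs involve finitely many vertices in each degree, so they apply to that quiver as well. In this way the three theorems describe the whole of category $\cO$, for every flavour.
\end{Remark}

We note two limitations. Biadjointness is false for general $\gamma$ (Example \ref{ex:notbi}), and when $\Bu_j$ is not a unit vector we prove the relations \eqref{eq:rel} only in the Grothendieck group. Also, for small flavours Theorem \ref{th:C} presents $\fn^-$ as an explicit span, but does not give a closed formula for the number of cuspidal modules.

\subsection{Relation to earlier work}
The action in \cite{KWWY} rests on Webster's weighted KLR algebras \cite{Web19}. The bialgebra structure on their Grothendieck groups, and a relation with covering quivers by deformation, appear there. Kang, Kashiwara and Oh \cite{KKO} treated cyclotomic KLR algebras for Borcherds-Cartan data, with one generator at each imaginary vertex. Kang, Kim and Tong \cite{KKT} categorified Borcherds-Bozec algebras, and their highest weight modules for the Jordan quiver.

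For the Jordan quiver the Coulomb branch algebras are spherical cyclotomic Cherednik algebras. The model for Theorem \ref{th:B} is the Heisenberg action and the count of simple Cherednik modules by support, due to Shan and Vasserot \cite{SV}. In Dynkin type, the representation $K$ was identified by Gibson \cite{Gib} and by Kamnitzer, Labelle, Leroux-Lapierre, Pinet and Weekes \cite{KLLPW}, using Demazure modules and Bott-Samelson varieties. Theorem \ref{th:C}(1) is a counterpart of their description for all quivers. Varagnolo and Vasserot \cite{VV} study category $\cO$ for arbitrary quivers by microlocal methods, which we do not use.

The idea of obtaining Borcherds generators from primitive elements is due to Sevenhant and Van den Bergh \cite{SVdB}. Towers of isotropic simple roots, and decompositions like Theorem \ref{th:B}(3), occur for Nakajima varieties in \cite{DHS}. Theorem \ref{th:exact} generalizes the exact sequence of Kang and Kashiwara \cite{KK}, and biadjointness for cyclotomic KLR algebras is proved in \cite{Kas,Web17}. Lemmas \ref{lem:mackey} and \ref{lem:triangular} adapt standard arguments for KLR algebras, see \cite{LV}. Proposition \ref{prop:trees} extends the dimension formula of Hu and Shi \cite{HS}.

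\section{Flavoured KLRW algebras}

\subsection{Chambers}
Extend the form $(\ ,\ )$ to $\Gamma^\Bw$. We consider dimension vectors $\beta$ for $\Gamma^\Bw$ with $\beta_\infty\le1$, and call $\beta$ {\bf framed} if $\beta_\infty=1$. The letters $\Bu,\Bv$ denote unframed vectors, and $\bar\Bv=\Bv+\alpha_\infty$.

The {\bf strands} of $\beta$ are the elements of $\sX=\{(i,r):1\le r\le\beta_i\}$, and $i$ is the label of $(i,r)$. The group $W=\prod\mathfrak S_{\beta_i}$ acts on $\R^\sX$. For distinct strands $p,p'$ we introduce the following {\bf walls}:
\begin{itemize}
\item a matter wall $a_p-a_{p'}=\vartheta_e$, of weight $1$, for each edge $e$ from the label of $p$ to that of $p'$;
\item one root wall $a_p=a_{p'}$, of weight $-2$, for each unordered pair with equal labels.
\end{itemize}
A {\bf chamber} is a component of the complement of the walls. It is {\bf dominant} if $a_{i,1}<a_{i,2}<\cdots$ on it, and {\bf integral} if its closure contains an integral point. A weakly dominant integral point $a$ lies in the closure of exactly one dominant chamber $C_a$.

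Let $d(C,D)$ be the total weight of the walls separating $C$ from $D$. A chamber lies {\bf between} two others if no wall separates it from both. For $\sY\subset\sX$, let $C|_\sY$ be the chamber obtained by forgetting the other strands. Let $C^\sY$ be the chamber reached by adding a large constant to the coordinates in $\sY$. Then
\begin{equation}\label{eq:total}
d(C,C^\sY)+d(C,C^{\sY^c})=-(\dim\sY,\dim\sY^c).
\end{equation}
The concatenation $C*C'$ of dominant chambers places $C'$ far to the right of $C$. Restriction and concatenation preserve integrality.

The {\bf graph} of $C$ has an arc $p\to p'$ for each wall $a_p-a_{p'}=c$ such that $a_p-a_{p'}<c$ on $C$. Thus each wall gives one arc, and $C=C^\sY$ exactly when no arc leaves $\sY$. A framed chamber is {\bf unsteady} if $C=C^\sY$ for some nonempty $\sY\not\ni\infty$.

\subsection{The algebras}
Let $G$ and $N$ be the group and representation attached to $\beta$, with no factor of $G$ at $\infty$. Let $S=\C[x_p:p\in\sX]$, with $x_\infty=0$ and $\deg x_p=2$. Let $N_C\subset N$ be spanned by the matrix entries from $p$ to $p'$ along $e$ such that $a_p-a_{p'}>\vartheta_e$ on $C$. We write $\eu(C,D)\in S$ for the product of the weights of $N_C/(N_C\cap N_D)$. For dominant $C$, put $X_C=G\times^BN_C$, and define
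\[
R_\beta=\bigoplus_{C,C'}H^G_*(X_C\times_NX_{C'}),
\]
where $C,C'$ run over the integral dominant chambers. This convolution algebra has idempotents $e_C$. It is the flavoured KLRW algebra of \cite{KWWY}, with equivalent idempotents identified. The {\bf steadied quotient} $T_\Bv$ is the quotient of $R_{\bar\Bv}$ by the ideal generated by the unsteady $e_C$.

Using all dominant chambers gives instead the weighted algebras $R^\R_\beta$ and $T^\R_\Bv$. For these we also allow $\vartheta_e\in\Z$ on the new edges. They will only serve as a tool.

We use the following standard facts, see \cite[\S\S2, 4]{Web19} and \cite[\S8.6]{CG}. The first two follow from the decomposition of $X_C\times_NX_{C'}$ by relative position of flags, and torus localization.
\begin{enumerate}
\item[(R1)] The polynomial representation embeds $e_CRe_{C'}$ in $\operatorname{Frac}(S)\rtimes W$, compatibly with products. The closures of the cells give a left and right $S$-basis $\psi_w$, $w\in W$, with $\deg\psi_w=d(C,wC')$ and
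\[
\psi_w=\pm\frac{\eu(C,wC')}{\prod_{\alpha>0>w^{-1}\alpha}\alpha}\,w+\sum_{w'<w}c_{w'}w'.
\]
Also $\eu(C,wC')\,w\in e_CRe_{C'}$; this is the class of the fibre over $wB$.
\item[(R2)] Let $m\in\R^\sX$ be weakly dominant, with stabilizer $W_m$. Consider the dominant chambers whose closure contains $m$. Between them, the $\psi_w$ with $w\in W_m$ span over $S$ a subalgebra $R^m$. It is the convolution algebra for the centralizer of $m$ and the matrix entries whose walls contain $m$. If $m$ lies on no matter wall, it is the nilHecke algebra of $W_m$. In the same way, concatenation gives a map $R_\beta\otimes R_{\beta'}\to R_{\beta+\beta'}$, which is the obvious inclusion in terms of (R1).
\item[(R3)] $R_\beta$ is the equivariant Ext algebra of the pushforwards of the perverse constant sheaves on the $X_C$. So its simple modules $L$ correspond to the simple perverse summands, and it is graded Morita equivalent to a non-negatively graded algebra with semisimple degree zero part. In the corresponding normalization, which we always use, each $\dim_qe_CL$ is invariant under $q\mapsto q^{-1}$.
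\end{enumerate}

Let $\Res_{\beta,\beta'}$ be multiplication by $\sum e_{C*C'}$. Write $\Ind$ and $\Coind$ for its left and right adjoints, and $M\circ M'=\Ind(M\boxtimes M')$. The projective cover of $L$ is $P_L$. If $a$ is the weakly dominant lift of $\gamma$, then (R2) gives $Re_{C_a}\cong P_\gamma^{\oplus|W_a|}$ for a projective $P_\gamma$, up to shifts. The following results are proved in \cite{KWWY} for all quivers, including those with loops.

\begin{Theorem}[{\cite[Corollary 9.6, Theorems 9.12 and 9.14]{KWWY}}]\label{th:KWWY}
Integral Gelfand-Tsetlin modules over $\cA_\varphi(\Bv,\Bw)$, respectively $\cA_\varphi(\Bu,0)$, are equivalent to finite dimensional modules over $R_{\bar\Bv}$, respectively $R_\Bu$, on which the $x_p$ are nilpotent. The functor $\cW_\gamma$ corresponds to $\Hom(P_\gamma,-)$, parabolic restriction corresponds to $\Res_{\Bu,\bar\Bv}$, and $\cO(\Bv)$ corresponds to the $T_\Bv$-modules.
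\end{Theorem}

For a finitely generated graded projective $R_\Bu$-module $P$, define adjoint functors between modules over $T_\Bv$ and $T_{\Bu+\Bv}$ by
\[
F_PM=T_{\Bu+\Bv}\otimes_{R_{\Bu+\bar\Bv}}(P\circ M),\qquad E_PM=\Hom_{R_\Bu}(P,\Res_{\Bu,\bar\Bv}M).
\]
Then $\ind_\gamma=F_{P_\gamma}$ and $\res_\gamma=E_{P_\gamma}$. By transitivity of restriction, $F_PF_{P'}\cong F_{P\circ P'}$.

\subsection{Induction and restriction}
The lemmas of this subsection hold for both $R$ and $R^\R$.

\begin{Lemma}\label{lem:between}
Let $C,D,C'$ be dominant, and suppose that $yD$ lies between $C$ and $yzC'$. Then the product of $\psi_y\in e_CRe_D$ and $\psi_z\in e_DRe_{C'}$ lies in $\pm\psi_{yz}+\sum_{w<yz}S\psi_w$.
\end{Lemma}
\begin{proof}
The condition on root walls gives $\ell(yz)=\ell(y)+\ell(z)$. The condition on matter walls gives $\eu(C,yD)\eu(yD,yzC')=\eu(C,yzC')$. Now compare leading terms in (R1).
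\end{proof}

\begin{Lemma}\label{lem:mackey}
Let $M$ and $M'$ be modules over $R_\beta$ and $R_{\beta'}$.
\begin{enumerate}
\item For any module $Q$ over $R_\beta\otimes R_{\beta'}$, summing over subsets $\sY$ of dimension $\beta'$,
\begin{align*}
e_C\Ind Q&=\bigoplus_\sY q^{d(C,C^\sY)}(e_{C|_{\sY^c}}\otimes e_{C|_\sY})Q,\\
\Res_{\beta,\beta'}Re_C&=\bigoplus_\sY q^{d(C,C^\sY)}Re_{C|_{\sY^c}}\boxtimes Re_{C|_\sY}.
\end{align*}
The first formula also holds for $\Coind$, up to shifts.
\item Each restriction of $M\circ M'$ has a natural filtration, indexed by the compatible decompositions $\beta=\beta_1+\beta_2$, $\beta'=\beta_1'+\beta_2'$. The subquotient is obtained from $q^{-(\beta_2,\beta_1')}\Res_{\beta_1,\beta_2}M\boxtimes\Res_{\beta'_1,\beta'_2}M'$ by exchanging the middle factors and inducing.
\item Up to shift, $M\circ M'\cong\Coind(M'\boxtimes M)$ naturally.
\end{enumerate}
\end{Lemma}
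\begin{proof}
(1) We have $C^\sY=y_\sY(C|_{\sY^c}*C|_\sY)$ for a minimal coset representative $y_\sY$. This chamber lies between $C$ and any $D$ with $D=D^\sY$. By Lemma \ref{lem:between}, the products of $\psi_{y_\sY}$ with the basis of $R_\beta\otimes R_{\beta'}$ are unitriangular with respect to the basis (R1). The same holds on the other side.

(2) Filter the bimodule $\Res\Ind$ by supports in $W$, using the Bruhat order on double cosets. A minimal representative $\sigma$ exchanges the middle two of four blocks. Between fourfold concatenations, the leading coefficient of $\psi_\sigma$ is independent of the four chambers and symmetric in each block. Its other terms lie in smaller double cosets. So $r\otimes r'\mapsto r\psi_\sigma r'$ defines a map from the asserted bimodule to the subquotient.

Let $C$ and $wC'$ be concatenations with second blocks $\sY$ and $\sY'$. The sequence $C$, $(C^{\sY'})^\sY$, $C^{\sY'}$, $wC'$ crosses each wall at most once. Hence our map is onto, by Lemma \ref{lem:between}. Between fixed idempotents both sides are free over $S$, of rank the size of the double coset. So the map is bijective.

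(3) The top quotient in (2) is a map $\pi\colon\Res_{\beta',\beta}(M\circ M')\to M'\boxtimes M$, which gives $M\circ M'\to\Coind(M'\boxtimes M)$. In the decompositions (1), its entries are $\pi(\psi_{y_{\sY'}^{-1}}\psi_{y_\sY}\otimes-)$. Let $\sigma$ be the minimal element of the top double coset, so that $\ell(y_{\sY^c})+\ell(y_\sY)=\ell(\sigma)$. If $\ell(y_{\sY'})\le\ell(y_{\sY^c})$, the entry vanishes unless $y_{\sY'}^{-1}y_\sY=\sigma$, that is, $\sY'=\sY^c$. In that case it is $\pm1$, because $C$ lies between $C^{\sY^c}$ and $C^\sY$. So the matrix is triangular and invertible.
\end{proof}

\subsection{Characters}
Let $\chi(a)=\sum_pa_p$, and let $a\vee b$ be the coordinatewise maximum. If $w\notin W_m$, then $\chi(m\vee wm)>\chi(m)$.

\begin{Lemma}\label{lem:max}
Let $\epsilon_m$ be the unit of $R^m$. Then $\epsilon_mR^\R\epsilon_m$ is spanned by $R^m$ and by elements that factor through chambers whose closure contains a $W$-translate of some $m\vee wm$, with $w\notin W_m$. The same holds for $R$ if $m$ is integral.
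\end{Lemma}
\begin{proof}
Let $C,C'$ have $m$ in their closures, and let $w\notin W_m$. Each half-space $a_p-a_{p'}<c$ is closed under $\vee$. Hence so is the intersection of those half-spaces, bounded by walls, that contain both $C$ and $wC'$. So some chamber between $C$ and $wC'$ has $m\vee wm$ in its closure. Apply Lemma \ref{lem:between} and induction on the Bruhat order.
\end{proof}

\begin{Lemma}\label{lem:char}
The characters $C\mapsto\dim e_CL$ of the graded simple $R_\beta$-modules are linearly independent.
\end{Lemma}
\begin{proof}
Among the weakly dominant integral points $a\le0$ with $e_{C_a}L\ne0$, choose one maximizing $\chi$. By Lemma \ref{lem:max}, $e_{C_a}Re_{C_a}$ acts on $e_{C_a}L$ through its quotient by higher chambers, which is a quotient of a nilHecke algebra. A nilHecke algebra has one graded simple module, so $L$ is the only simple module for which $a$ is a maximizer. Given a linear relation, choose $L$ in it with $\chi(a)$ largest, and evaluate at $C_a$.
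\end{proof}

Let $\cH_\beta$ be the $\R(q)$-span of the graded characters of the simple $R_\beta$-modules. It contains the character $[M]$ of every finitely generated graded module. By (R3), the $[P_L]$ form a second basis. Define a bilinear form by $\{[P_L],[L']\}=\delta_{LL'}$. The $[Re_C]$ span $\cH_\beta$, and $\{[Re_C],[M]\}=\dim_qe_CM$. Hence the form is symmetric, by (R1).

Induction and restriction define a product and a coproduct $\Delta$, which are adjoint for this form. By Lemma \ref{lem:mackey}(2), $\Delta$ is multiplicative for the rule
\[
(x\otimes y)(x'\otimes y')=q^{-(\dim y,\dim x')}xx'\otimes yy'.
\]
Let $A\subset\R(q)$ be the local ring at $q=1$, and let $\cH_A$ be the $A$-span of the unframed $[P_L]$. Then $\cU=\cH_A/(q-1)$ is a graded connected Hopf algebra. By Lemma \ref{lem:char} it is spanned by the $[P_\gamma]$. By Lemma \ref{lem:mackey}(1), the series $\sum_\gamma t^\gamma[P_\gamma]$ is group-like.

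\section{Functors on category $\cO$}

\subsection{A filtration}
The two lemmas of this subsection also hold for $T^\R$.

\begin{Lemma}\label{lem:fd}
The algebra $T_\Bv$ is finite dimensional.
\end{Lemma}
\begin{proof}
Let $\sY\not\ni\infty$ be nonempty. By (R1), the polynomial $\eu(C,C^\sY)\eu(C^\sY,C)$ vanishes in $e_CT_\Bv e_C$. It is a product of forms $x_p-x_{p'}$ with $p\in\sY$ and $p'\notin\sY$. So it does not vanish at a point whose set of nonzero coordinates is $\sY$. The image of $S$ is therefore supported at the origin, and $T_\Bv$ is finite over $S$.
\end{proof}

Let $Q$ be a finitely generated graded $R_{\bar\Bv}$-module. Let $Q_\Bu$ be the largest quotient of $\Res_{\bar\Bv-\Bu,\Bu}Q$ which is a module over $T_{\Bv-\Bu}\otimes R_\Bu$. Write $Z_\Bu$ for the ring $S^W$ in dimension $\Bu$. It is central in $R_\Bu$, and is a polynomial ring in $|\Bu|$ variables.

\begin{Lemma}\label{lem:filt}
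If each $Q_\Bu$ is free over $Z_\Bu$, then $Q$ has a filtration with subquotients $\Ind Q_\Bu$, one for each $\Bu$.
\end{Lemma}
\begin{proof}
Abbreviate $\Res_{\bar\Bv-\Bu,\Bu}$ to $\Res_\Bu$. Let $Q_{\ge k}$ be the submodule generated by the $\Res_\Bu Q$ with $|\Bu|\ge k$. Fix $\Bu$ with $|\Bu|=k$. If $C=C^{\sY'}$ with $\infty\notin\sY'\not\subset\sY$, then $C|_{\sY^c}$ is unsteady. So Lemma \ref{lem:mackey}(1) shows that $\Ind Q_\Bu$ and $\Coind Q_\Bu$ are killed by $\Res_{\Bu'}$ when $|\Bu'|\ge k$ and $\Bu'\ne\Bu$, while $\Res_\Bu$ takes both of them to $Q_\Bu$.

The module $\Res_\Bu(Q/Q_{\ge k+1})$ is a quotient of $Q_\Bu$. The map $Q\to\Coind Q_\Bu$ kills $Q_{\ge k+1}$, so these two modules are equal. We obtain surjections
\begin{equation}\label{eq:surj}
\bigoplus_{|\Bu|=k}\Ind Q_\Bu\to Q_{\ge k}/Q_{\ge k+1},
\end{equation}
whose kernels are killed by all $\Res_{\Bu'}$ with $|\Bu'|\ge k$.

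So far we have not used the hypothesis. By Lemma \ref{lem:fd}, the source of \eqref{eq:surj} has Krull dimension at most $k$ over $Z_\Bv$. Thus any finitely generated module killed by all $\Res_{\Bu'}$ with $|\Bu'|\ge k$ has dimension less than $k$. This applies to the kernel of \eqref{eq:surj}.

Under the hypothesis, each $\Ind Q_\Bu$ is a finite free $Z_\Bu$-module, by Lemma \ref{lem:mackey}(1). So it is Cohen-Macaulay of dimension $k$ over $Z_{\Bv-\Bu}\otimes Z_\Bu$, and hence over $Z_\Bv$. A Cohen-Macaulay module has no nonzero submodule of smaller dimension. Therefore \eqref{eq:surj} is injective.
\end{proof}

\subsection{Exactness and commutators}

\begin{Theorem}\label{th:exact}
Let $P$ be a graded projective $R_\Bu$-module, and write the sum of its restrictions as $\bigoplus P'\boxtimes P''$. For a finite dimensional graded $T_\Bv$-module $M$, the module $P\circ M$ has a filtration with subquotients
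\[
q^{-(\dim P'',\bar\Bv)}(F_{P'}M)\circ P'',
\]
where $\dim P''$ is the dimension vector of $P''$. The functor $F_P$ is exact.
\end{Theorem}
\begin{proof}
Since $M$ is killed by unsteady idempotents, the Mackey filtration of $\Res_{\Bu'}(P\circ M)$ has only one nonzero piece. It is the sum of the $q^{-(\Bu',\bar\Bv)}(P'\circ M)\boxtimes P''$ with $\dim P''=\Bu'$. So Lemma \ref{lem:filt} applies, and gives the filtration.

One subquotient is $F_PM$, and the others involve $F_{P'}$ for smaller dimension vectors. By induction on $|\Bu|$, the character $[F_PM]$ is additive on short exact sequences in $M$. A right exact functor with this property is exact. The graded bimodule defining $F_P$ is thus projective over $T_\Bv$, so $F_P$ is exact on ungraded modules too.
\end{proof}

This proves Theorem \ref{th:A}(1). Extending linearly from $x=[P_L]$, we obtain operators $E_x,F_x$ on the span of the characters of $T$-modules, for all unframed $x\in\cH$. We have $E_x=(\{x,\cdot\}\otimes1)\Delta$. If $x\in\cH_A$, they specialize at $q=1$ to operators on $K$, which depend only on the image of $x$ in $\cU$.

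\begin{Proposition}\label{prop:comm}
Let $x\in\cH_\Bu$ and $y\in\cH_{\Bu'}$ be primitive. For $m$ in the span of the $T_\Bv$-modules,
\begin{gather*}
F_ym=ym-q^{-(\Bu',\bar\Bv)}my,\\
E_xF_ym-q^{-(\Bu,\Bu')}F_yE_xm=\{x,y\}\big(1-q^{-2(\Bu,\bar\Bv)}\big)m.
\end{gather*}
\end{Proposition}
\begin{proof}
The first formula follows from Theorem \ref{th:exact}. Since $x$ is orthogonal to all proper products, we have $E_x(zz')=E_x(z)z'+q^{-(\Bu,\dim z)}zE_x(z')$, and $E_x(y)=\{x,y\}$. Put $n=-(\Bu,\bar\Bv)$ and $n'=-(\Bu',\bar\Bv)$. Then
\begin{align*}
E_xF_ym&=\{x,y\}(1-q^{n+n'})m+q^{-(\Bu,\Bu')}yE_x(m)-q^{n'}E_x(m)y,\\
F_yE_xm&=yE_x(m)-q^{n'+(\Bu,\Bu')}E_x(m)y.
\end{align*}
Finally, $\{x,y\}=0$ unless $\Bu=\Bu'$.
\end{proof}

\section{The Euler form}

\subsection{A sum over trees}
For framed chambers $C,D$, let $n_{pp'}(C,D)$ be the total weight of the walls that give an arc $p\to p'$ in the graphs of both $C$ and $D$. A {\bf tree} is a map $\tau\colon\sX\setminus\{\infty\}\to\sX$ whose iterates take every strand to $\infty$.

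\begin{Proposition}\label{prop:trees}
For both $T=T_\Bv$ and $T=T^\R_\Bv$,
\[
\dim e_CTe_{C'}=\sum_{w\in W}\ \sum_{\text{trees }\tau}\ \prod_{p\ne\infty}n_{p\,\tau(p)}(C,wC').
\]
\end{Proposition}
\begin{proof}
Apply Lemma \ref{lem:filt} to $Re_{C'}$. By Lemma \ref{lem:mackey}(1),
\begin{equation}\label{eq:rec}
\dim_qe_CRe_{C'}=\sum_{\sY,\sY'}q^{d(C,C^\sY)+d(C',C'^{\sY'})}\dim_q\big(e_{C|_{\sY^c}}Te_{C'|_{\sY'^c}}\big)\dim_q\big(e_{C|_\sY}Re_{C'|_{\sY'}}\big),
\end{equation}
where $\sY,\sY'$ have equal dimension and avoid $\infty$. This determines the graded dimensions for $T$, by induction on $\Bv$.

Consider directed graphs on $\sX$ without loops or repeated arcs, and with no arc leaving $\infty$. Give such a graph the weight
\[
\prod_{p\to p'\text{ present}}(1-q^{2n_{pp'}})\prod_{p\to p'\text{ absent}}q^{2n_{pp'}},\qquad n_{pp'}=n_{pp'}(C,D).
\]
These weights sum to $1$. Let $\rho(C,D)$ be the total weight of the graphs in which every strand has a path to $\infty$. Sorting all graphs by the set $\sY$ of strands with no such path, we get
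\[
\sum_\sY\rho(C|_{\sY^c},D|_{\sY^c})\prod_{p\in\sY,\,p'\notin\sY}q^{2n_{pp'}}=1.
\]
Also, checking one wall at a time,
\[
d(C,C^\sY)+d(C|_{\sY^c},D|_{\sY^c})+d(C|_\sY,D|_\sY)+d(D,D^\sY)=d(C,D)+2\sum_{p\in\sY,\,p'\notin\sY}n_{pp'}.
\]
Take $D=wC'$. A pair $(w,\sY)$ is the same as $\sY,\sY'$ together with label-preserving bijections $\sY'\to\sY$ and $\sY'^c\to\sY^c$. In view of (R1), the solution of \eqref{eq:rec} is therefore
\[
\dim_qe_CTe_{C'}=(1-q^2)^{-|\Bv|}\sum_wq^{d(C,wC')}\rho(C,wC').
\]
Each graph counted by $\rho$ has at least $|\Bv|$ arcs, with equality exactly for trees. Now let $q\to1$.
\end{proof}

\subsection{Passing to the cover}
In this subsection, points of $\R^\sX$ have coordinate $0$ at $\infty$. Call $a$ generic if no two coordinates differ by an element of $\frac12\Z$. For $m\in(\frac12\Z)^\sX$, lift each strand $p$ with label $i\in I$ to the vertex $\hat p=(i,m_p)$ of $\hat\Gamma$. Let $\hat f(a,m)$ be the product of the $\hat f_{\hat p}$, written from left to right in increasing order of $a_p-m_p$. For generic $a$, define
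\[
\Psi(a)=\sum_{m\,:\,a_p<m_p\text{ for all }p\ne\infty}\hat f(a,m)\hat\one\ \in\hat V_\Bv.
\]
Only finitely many terms are nonzero, and $\Psi(a)$ is unchanged if $a$ is permuted by $W$.

\begin{Lemma}\label{lem:cover}
If $a\in C$ and $a'\in C'$ are generic, then $\dim e_CT^\R e_{C'}=\langle\Psi(a),\Psi(a')\rangle$.
\end{Lemma}
\begin{proof}
In Proposition \ref{prop:trees}, expand each factor as a sum over walls. A tree with a wall on each arc determines a unique point $m\in(\frac12\Z)^\sX$ lying on those walls. The walls through $m$ that involve $p,p'\ne\infty$ have total weight $-(\alpha_{\hat p},\alpha_{\hat p'})$. Those involving $p$ and $\infty$ have total weight $(\hat\lambda,\alpha_{\hat p})$.

Fix $w$ and $m$, and put $b=a-m$ and $b'=wa'-m$. A wall through $m$ gives an arc $p\to p'$ for both chambers exactly when $b_p<b_{p'}$ and $b'_p<b'_{p'}$. Any choice of one such arc leaving each $p\ne\infty$ is acyclic, and so is a tree. There is no such choice unless all $b_p$ and $b'_p$ with $p\ne\infty$ are negative, as one sees by taking the largest coordinate. In that case the contribution of $(w,m)$ is
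\[
\prod_{p\ne\infty}\Big(\hat\lambda-\sum_{p'\ne\infty\,:\,b_p<b_{p'},\ b'_p<b'_{p'}}\alpha_{\hat p'},\ \alpha_{\hat p}\Big).
\]
Now compute $\langle\hat f(a,m)\hat\one,\hat f(a',m')\hat\one\rangle$ by moving the factors of $\hat f(a,m)$ across, leftmost first, and commuting them to the right. The result is the sum of exactly these products over all $w$ with $wm'=m$. Summing over $m$ and $m'$ proves the lemma.
\end{proof}

\begin{Theorem}\label{th:pos}
The Cartan matrices of $T^\R_\Bv$ and $T_\Bv$ are positive definite. The assignment $[Te_C]\mapsto\Psi(a)$, for generic $a\in C$, defines an isometry $K_\R(T^\R_\Bv\text{-}\mathrm{mod})\cong\hat V_\Bv$ and an isometric embedding $K_\R(\cO(\Bv))\to\hat V_\Bv$.
\end{Theorem}
\begin{proof}
First, the $\Psi(a)$ span $\hat V_\Bv$. Any monomial has the form $\hat f(a,m)\hat\one$ with $a$ slightly smaller than $m$ in each coordinate. The other terms of $\Psi(a)$ then have $m'\ge m$ and $\chi(m')>\chi(m)$. Since $\hat V_\Bv$ has finitely many weights, the claim follows by downward induction. By Lemma \ref{lem:cover}, the matrix $(\dim e_CT^\R e_{C'})$ is positive semidefinite of rank $\dim\hat V_\Bv$.

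Next we show that $T^\R_\Bv$ has at most $\dim\hat V_\Bv$ simple modules. If $C$ is not unsteady, then every strand has a path to $\infty$ in the graph of $C$. So $\overline C$ has a greatest element, whose coordinates are the minimal sums of the constants $c$ along such paths. It lies in $(\frac12\Z)^\sX$.

Given a simple module $M$, choose such a point $m$ with $\chi(m)$ maximal among the chambers with $e_CM\ne0$. It is weakly dominant, so it is determined by the dimension vector $\hat\Bv=\sum\alpha_{\hat p}$. Let $\mathscr I$ be the ideal generated by the chambers on which $\chi$ takes a value greater than $\chi(m)$. Then $M$ is determined by the simple module $\epsilon_mM$ over $\epsilon_m(R^\R/\mathscr I)\epsilon_m$. By Lemma \ref{lem:max}, this algebra is a quotient of $R^m$.

By (R2), $R^m$ is the weighted algebra of $\hat\Gamma$, with dimension $\hat\Bv$, framing $\hat\lambda$, and all weights zero. Its unsteady idempotents lie in $\mathscr I$, since in those chambers $m$ can be increased along a subset of the strands. Its steadied quotient is Morita equivalent to the cyclotomic KLR algebra for $(\hat\lambda,\hat\Bv)$, by \cite[Theorem 3.6]{Web19} and \cite[Theorem 4.18]{Web17}. That algebra has $\dim\hat V_{\hat\lambda-\hat\Bv}$ simple modules \cite{LV,KK}. Summing over $\hat\Bv$ gives the bound.

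Comparing the bound with the rank, we see that the $[T^\R e_C]$ span the Grothendieck group of projectives, and that the Cartan matrix is positive definite. This proves the assertions about $T^\R$.

Let $e$ be the sum of the integral idempotents. The natural surjection $T_\Bv\to eT^\R_\Bv e$ is an isomorphism, by Proposition \ref{prop:trees}. So the Cartan matrix of $T_\Bv$ is a principal submatrix of that of $T^\R_\Bv$. The $[T_\Bv e_C]$ span $K_\R(\cO(\Bv))$ by Lemma \ref{lem:char}, and the remaining assertions follow.
\end{proof}

Thus the indecomposable projectives form a basis of $K$, and the {\bf Euler form} $\langle[P],[M]\rangle=\dim\Hom(P,M)$, for $P$ projective, is an inner product. The operators $E_x$ and $F_x$ are adjoint for $x\in\cU$. Let $\one\in K$ be the class of the simple $T_0$-module.

\begin{Corollary}\label{cor:faithful}
Fix $\Bu$. If all $w_i$ are large, then $x\mapsto F_x\one$ is injective on $\cU_\Bu$.
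\end{Corollary}
\begin{proof}
Let $e$ be the sum of the idempotents in which $\infty$ lies far to the right of all other strands. Then $eR_{\bar\Bu}e=R_\Bu$. A basis element $\psi_w$ between one of these chambers and an unsteady chamber has degree at least $\min w_i-|\Bu|^2$. So for large $\Bw$, the kernel of $R_\Bu\to eT_\Bu e$ kills every graded simple module. The functors $F_{P_L}$ then take the simple $T_0$-module to distinct indecomposable projectives.
\end{proof}

\section{Cuspidal modules}

\subsection{Depth}
The {\bf depth} $\dep(M)$ of a simple $R_\beta$-module is the largest $l$ such that $\Res_{\beta_1,\dots,\beta_l}M\ne0$ for some nonzero $\beta_1,\dots,\beta_l$. We ignore gradings in this subsection.

\begin{Lemma}\label{lem:GK}
The corresponding Gelfand-Tsetlin module has Gelfand-Kirillov dimension $\dep(M)$ if $\beta$ is unframed, and $\dep(M)-1$ if $\beta$ is framed.
\end{Lemma}
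\begin{proof}
By \cite[Lemma 4.11]{KWWY}, the Gelfand-Kirillov dimension is the dimension of the Zariski closure of the set of weights. These weights are the integral points of the $\overline C$ with $e_CM\ne0$, taken with $a_\infty=0$ in the framed case.

Suppose that the graph of $C$ has $l$ strongly connected components. Then $l$ is the largest number of factors in an expression of $C$ as a concatenation. Within a component the differences of coordinates are bounded, and the recession cone of $\overline C$ has dimension $l$. So the integral points of $\overline C$ have Zariski closure of dimension $l$. Fixing $a_\infty$ lowers this by one.
\end{proof}

In particular, the unframed simples of depth one are the cuspidal modules, and the simple $T$-modules of depth one are the finite dimensional simples in category $\cO$.

If $\dep(M)=l$, each composition factor of an $l$-fold restriction has the form $L_1\boxtimes\dots\boxtimes L_l$, with all $L_k$ of depth one. We call $L_1\cdots L_l$ a {\bf word} of $M$. For simple modules $X,Y,M$, the Mackey filtration and transitivity of restriction give:
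\begin{enumerate}
\item[(D1)] If $M$ is a composition factor of $X\circ Y$, then $\dep M\le\dep X+\dep Y$. In case of equality, every word of $M$ is a shuffle of words of $X$ and $Y$.
\item[(D2)] If $X\boxtimes Y$ is a composition factor of a restriction of $M$, then $\dep M\ge\dep X+\dep Y$. In case of equality, concatenating words of $X$ and $Y$ gives a word of $M$.
\end{enumerate}

Taking a word in the socle of a restriction shows that $M$ is a quotient of some $L_1\circ\dots\circ L_l$. So all words of $M$ are rearrangements of one another. Two distinct rearrangements differ in at least two places, and so have no $\Ext^1$ between them, by the K\"unneth formula. Hence every word of $M$ occurs in the socle of a restriction.

For $L$ cuspidal, let $\varepsilon_L(M)$ be the largest $n$ such that a word of $M$ begins with $L^n$.

\begin{Lemma}\label{lem:triangular}
Let $\dep M=l$ and $0<n=\varepsilon_L(M)<l$. There are simples $X$ and $Y$, of depths $n$ and $l-n$, such that $P_X\circ P_Y$ is the sum of $P_M$ and of projectives $P_{M'}$ with either $\dep M'>l$, or $\dep M'=l$ and $\varepsilon_L(M')>n$. In the latter case $M'$ has the same letters as $M$. If $M$ is a $T$-module, so is $Y$.
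\end{Lemma}
\begin{proof}
A word $L^nL_{n+1}\cdots L_l$ in the socle gives a nonzero map
\[
L^{\circ n}\boxtimes(L_{n+1}\circ\dots\circ L_l)\to\Res M.
\]
Let $X\boxtimes Y$ be a simple submodule of the image. Then $M$ is a quotient of $X\circ Y$. By (D1), $X$ has word $L^n$ and $\dep Y=l-n$. By (D2), $\varepsilon_L(Y)=0$.

Call a composition factor $X'\boxtimes Y'$ of a restriction {\bf special} if $X'$ has word $L^n$ and $\dep Y'=l-n$. Suppose that a special factor occurs in a Mackey piece of $X\circ Y$. Then $X'$ is a factor of $X_1\circ Y_1$ and $Y'$ is a factor of $X_2\circ Y_2$, where $X_1\boxtimes X_2$ and $Y_1\boxtimes Y_2$ occur in restrictions of $X$ and $Y$. All the inequalities given by (D1) and (D2) must be equalities. If $Y_1$ had nonzero dimension vector, a word of $Y$ would begin with $L$. So only the identity piece contributes, and $X\boxtimes Y$ is the only special factor of $X\circ Y$, with multiplicity one. It follows that $X\circ Y$ has simple head $M$, and that $X\boxtimes Y$ is the only special factor of $M$.

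The multiplicity of $P_{M'}$ in $P_X\circ P_Y$ is $[\Res M':X\boxtimes Y]$. If this is nonzero, (D2) gives $\dep M'>l$, or $\dep M'=l$ and $\varepsilon_L(M')\ge n$. If $\dep M'=l$ and $\varepsilon_L(M')=n$, then the previous paragraph applies to $M'$. It shows that $M'$ is the head of $X\circ Y$, so $M'=M$.
\end{proof}

\subsection{Powers of a cuspidal module}

\begin{Lemma}\label{lem:powers}
Let $L$ be cuspidal, and put $\Bu=\Bu_L$.
\begin{enumerate}
\item If $(\Bu,\Bu)\ne0$, there is at most one simple module with word $L^n$.
\item If $(\Bu,\Bu)=0$, each $L^{\circ n}$ is semisimple. The classes of the simple modules with words $L^n$, $n\ge0$, span a Hopf subalgebra of $\cH$. It is isomorphic to the ring of symmetric functions, with the simples corresponding to Schur functions.
\end{enumerate}
\end{Lemma}
\begin{proof}
The composition factors of $\Res_{\Bu,\dots,\Bu}L^{\circ n}$ are $q^{-(\Bu,\Bu)\ell(\sigma)}L^{\boxtimes n}$, for $\sigma\in\mathfrak S_n$. Every simple graded quotient of $L^{\circ n}$ has an unshifted copy of $L^{\boxtimes n}$ in its restriction. In case (1) there is only one such copy, so $L^{\circ n}$ has simple head.

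In case (2) all the copies are unshifted. Graded multiplicities in the restriction of a normalized simple are invariant under $q\mapsto q^{-1}$. So all the simples in the head of $L^{\circ n}$ are unshifted. By (R3), the composition factors of the radical have strictly positive shifts. On the other hand, reversing the order of the factors in Lemma \ref{lem:mackey}(1) and using \eqref{eq:total} shows that $[L^{\circ n}]$ is invariant under $q\mapsto q^{-1}$. Hence the radical is zero.

Each nonzero restriction of $L^{\circ n}$ to two factors is filtered by unshifted modules $L^{\circ k}\boxtimes L^{\circ(n-k)}$. It is therefore semisimple, by (R3). So the summands of the $L^{\circ n}$ span over $\Z$ a Hopf algebra with non-negative structure constants. Frobenius reciprocity makes its product adjoint to its coproduct, with the simples orthonormal. Its only primitive basis element is $[L]$. Zelevinsky's theorem \cite[Theorem 3.1]{Zel} states that such a positive self-adjoint Hopf algebra is the ring of symmetric functions, with its Schur basis.
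\end{proof}

Let $\cU^{\ge r}\subset\cU$ be the span of the $[P_M]$ with $\dep M\ge r$. By (D2), $\cU^{\ge r}\cU^{\ge s}\subset\cU^{\ge r+s}$. Let $\cD^{\ge r}\subset\cU^{\ge r}$ be the sum of the $\cU^{\ge s}\cU^{\ge s'}$ with $s,s'\ge1$ and $s+s'\ge r$. Let $K^{\ge r}\subset K$ be the span of the projective covers of the simples of Gelfand-Kirillov dimension at least $r$. Put $J_\Bu^{\ge r}=\{j\in J:\Bu_j=\Bu,\ n_j\ge r\}$.

\begin{Proposition}\label{prop:gens}
Let $r\ge1$.
\begin{enumerate}
\item $\dim\cU_\Bu^{\ge r}/\cD_\Bu^{\ge r}\le|J_\Bu^{\ge r}|$.
\item $K^{\ge r}=\cU^{\ge r}K$, where $\cU$ acts by the operators $F_x$.
\item There are linearly independent primitive elements $\pi_j\in\cH_{\Bu_j}$, for $j\in J$, such that $\pi_j$ lies in the $\R(q)$-span of the $[P_M]$ with $\dep M\ge n_j$.
\end{enumerate}
\end{Proposition}
\begin{proof}
(1) Argue by downward induction on the depth $l$, working modulo $\cD^{\ge r}+\cU^{\ge l+1}$. If the words of $M$ involve two different letters, Lemma \ref{lem:triangular} and downward induction on $\varepsilon_L$ show that $[P_M]\equiv0$. Suppose that $M$ has word $L^l$ with $l\ge2$. If $(\Bu_L,\Bu_L)\ne0$, then $[P_L]^l$ is congruent to a positive multiple of $[P_M]$. If $(\Bu_L,\Bu_L)=0$, these classes multiply like Schur functions, modulo greater depth. So they span a space of dimension at most one modulo products. Thus at most one generator is needed for each element of $J^{\ge r}_\Bu$.

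(2) The inclusion $\supset$ follows from (D2). If a simple $T$-module has depth at least two, its words begin with an unframed letter. So Lemma \ref{lem:triangular} applies, and the same downward induction gives $K^{\ge r}\subset\sum_{n\ge1}\cU^{\ge n}K^{\ge r-n}$. Now use induction on $r$.

(3) For $j=(L,1)$ take $[L]$. For $j=(L,n)$ with $n>1$, take the $n$th power sum in Lemma \ref{lem:powers}(2). These elements involve disjoint sets of simples, so they are independent. Let $P_\bullet\to L$ be a minimal graded projective resolution. Then $P_\bullet^{\circ n}$ resolves $L^{\circ n}$, and by (D2) it involves only $P_M$ with $\dep M\ge n$. The same is true of the minimal resolution of any summand $X$. By (R3), its alternating sum converges to $[X]$ over $\R((q))$.
\end{proof}

\section{The Lie algebra action}

\subsection{Chevalley generators}

\begin{proof}[Proof of Theorem \ref{th:B}]
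Let $\Pi_\Bu$ be the $\R(q)$-span of the $\pi_j$ with $\Bu_j=\Bu$. Let $\mathfrak p_\Bu\subset\cU_\Bu$ be the image of $\Pi_\Bu\cap\cH_A$. Passing from a subspace to its specialization in this way preserves dimension. So $\dim\mathfrak p_\Bu=|J_\Bu^{\ge1}|$, and by Proposition \ref{prop:gens}(3),
\begin{equation}\label{eq:flag}
\dim(\mathfrak p_\Bu\cap\cU^{\ge r})\ge|J_\Bu^{\ge r}|.
\end{equation}

Let $x,y\in\Pi_\Bu\cap\cH_A$. Applying Proposition \ref{prop:comm} to $\one$, with $\Bu\cdot\Bw>0$, shows that $(1-q^2)\{x,y\}\in A$. Its value at $q=1$ defines a symmetric form $\kappa$ on $\mathfrak p_\Bu$, independent of the framing. We declare distinct $\mathfrak p_\Bu$ to be orthogonal. At $q=1$, Proposition \ref{prop:comm} becomes
\begin{equation}\label{eq:classical}
[E_x,F_y]=-\kappa(x,y)\,(\Bu,\bar\Bv)\quad\text{on }K_\R(\cO(\Bv)),\qquad x\in\mathfrak p_\Bu,\ y\in\mathfrak p_{\Bu'}.
\end{equation}

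Take $\Bw$ large and $0\ne x\in\mathfrak p_\Bu$. By Theorem \ref{th:pos} and Corollary \ref{cor:faithful},
\[
\kappa(x,x)\,\Bu\cdot\Bw=\langle F_x\one,F_x\one\rangle>0.
\]
So $\kappa$ is positive definite. The first formula of Proposition \ref{prop:comm} also shows that $E_zF_x\one=0$ for $z\in\cU_{\Bu'}$ with $\Bu'\ne0,\Bu$. Hence $F_x\one$ is orthogonal to $\cD^{\ge1}\one$, and so $\mathfrak p_\Bu\cap\cD^{\ge1}=0$. Combining this with \eqref{eq:flag} and Proposition \ref{prop:gens}(1), we get
\begin{equation}\label{eq:split}
\cU_\Bu^{\ge r}=(\mathfrak p_\Bu\cap\cU^{\ge r})\oplus\cD_\Bu^{\ge r},\qquad\dim(\mathfrak p_\Bu\cap\cU^{\ge r})=|J_\Bu^{\ge r}|.
\end{equation}

Choose a $\kappa$-orthonormal basis $\{y_j\}$ of each $\mathfrak p_\Bu$, with $y_j\in\cU^{\ge n_j}$. For $\Bu=\alpha_i$ we have $R_{\alpha_i}=\C[x]$, and we take $y_j=[R_{\alpha_i}]$. By \eqref{eq:split} and induction, the $y_j$ generate $\cU$, and $\cU^{\ge r}$ is spanned by the monomials with $\sum n_j\ge r$. Put $f_j=F_{y_j}$ and $e_j=E_{y_j}$, and let $h_j$ act on $K_\R(\cO(\Bv))$ by $-(\Bu_j,\bar\Bv)$. By \eqref{eq:classical}, the relations \eqref{eq:rel} hold for every framing.

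For $j\ne k$, these relations give
\[
\big\langle[f_j,f_k]\one,[f_j,f_k]\one\big\rangle=-(\Bu_j,\Bu_k)\,(\Bu_j+\Bu_k)\cdot\Bw.
\]
Hence $(\Bu_j,\Bu_k)\le0$. If $\Bu_j$ is not a unit vector, then $(\Bu_j,\alpha_i)\le0$ for all $i$, and so $(\Bu_j,\Bu_j)\le0$. This proves (1).

The common kernel of the $e_j$ is the orthogonal complement of $\cU^{\ge1}K=K^{\ge1}$. By Lemma \ref{lem:GK}, this complement has a basis given by the classes of the finite dimensional simples. It generates $K$, by induction on $\Bv$. A homogeneous orthonormal basis of it generates mutually orthogonal highest weight submodules. Each of them carries a positive definite contravariant form, so it is the quotient of a Verma module by the radical of that form. It is therefore the $\fg^\varphi$-module $V(\Bv)$, for the relevant $\Bv$ \cite[\S\S9.3, 9.4, 9.10]{Kac}. Changing the basis of the space of highest vectors gives (3). Since the $[P_\gamma]$ span $\cU$, we also obtain (2).

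Finally, $K^{\ge r}=\cU^{\ge r}K$ is spanned by the monomials in the $f_j$ with $\sum n_j\ge r$, applied to highest vectors. This is the part of $\bigoplus_LV(\Bv_L)$ whose second degree is at least $r$. Comparing dimensions proves (4).
\end{proof}

\begin{Corollary}\label{cor:U}
The assignment $f_j\mapsto y_j$ defines an isomorphism of Hopf algebras $U(\fn^-)\cong\cU$.
\end{Corollary}
\begin{proof}
Fix $\Bu$ and take $\Bw$ large. By Corollary \ref{cor:faithful}, a non-commutative polynomial of degree $\Bu$ in the generators vanishes in $\cU$ exactly when it kills the highest vector of $V(0)$. By the Weyl-Kac-Borcherds character formula \cite{Bor}, \cite[\S11.13]{Kac}, the module $V(0)$ agrees with the Verma module in degree $\Bu$. So this happens exactly when the polynomial vanishes in $U(\fn^-)$. The generators are primitive on both sides.
\end{proof}

\subsection{The explicit realization}

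\begin{proof}[Proof of Theorem \ref{th:C}]
Positivity is part of Theorem \ref{th:pos}. Let $a$ be the weakly dominant lift of $\gamma$. Increase its coordinates slightly, to get a generic point $a^+\in C_a$. Then $a^+_p<m_p$ exactly when $a_p-m_p\le-\frac12$. Strands with equal values of $a_p-m_p$ have $m_p-m_{p'}\in\Z$, so their generators commute. Hence $\Psi(a^+)/|W_a|$ is the coefficient of $t^\gamma$ in $\cdots g_{-1}g_{-1/2}\hat\one$. By Theorem \ref{th:pos}, it is also the image of the projective representing $\cW_\gamma$ on $\cO(\Bv)$. This proves (1).

For a generic unframed point $a$, put $\hat\Psi(a)=\sum_m\hat f(a,m)\in\prod_{\hat\Bu}U(\hat\fn^-)_{\hat\Bu}$. Translating $a$ far to the left gives a framed point whose image under $\Psi$ is $\hat\Psi(a)\hat\one$. In the weighted algebra, every dominant $\hat\lambda$ of finite support arises from a framing. So any linear relation in $\cU$ among the $[Re_C]$ holds among the $\hat\Psi(a)$, by Theorem \ref{th:pos}. The converse holds by Corollary \ref{cor:faithful}. Thus $\hat\Psi$ is a well-defined injective map on $\cU$.

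In a fixed degree $\hat\Bu$, only finitely many $m$ occur. So concatenation of points corresponds to multiplication, and $\hat\Psi$ is an algebra map with $\Psi(F_xz)=\hat\Psi(x)\Psi(z)$. It respects coproducts, since both are given by summing over subsets of the strands. As above,
\[
\hat\Psi\Big(\sum_\gamma t^\gamma[P_\gamma]\Big)=\cdots g_{-1/2}\,g_0\,g_{1/2}\cdots.
\]
On $U(\fn^-)$, the convolution logarithm of the identity is a projection onto $\fn^-$. It takes the group-like series $\sum t^\gamma[P_\gamma]$ to its logarithm. Since the $[P_\gamma]$ span $\cU$, Corollary \ref{cor:U} gives (2).

The first bound in (3) follows from (1). The second holds because $\hat\Psi(\fn^-)$ consists of translation-invariant Lie elements.

Suppose that the integers $2\vartheta_e$ have a common divisor $k\ge|\sX|$. Along a simple directed cycle in the graph of a chamber, the constants $c$ have positive sum, hence sum at least $k/2$. So the integers $\lfloor c\rfloor$ have non-negative sum. The inequalities $a_p-a_{p'}\le\lfloor c\rfloor$ then have an integral solution. Thus every chamber is integral. In the framed case this gives $T_\Bv=T^\R_\Bv$, and the first equality.

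In the unframed case, fix $m$ and a multilinear Lie monomial $\sum_\sigma c_\sigma\sigma$ in the strands, expanded as a sum over orderings $\sigma$. Let $a^\sigma$ be a generic point near $m$ such that $a^\sigma-m$ induces the ordering $\sigma$. Consider $\sum_\sigma c_\sigma\hat f(a^\sigma,m')$. If $m'-m$ is not constant, this sum is the image of a component of the iterated coproduct of our Lie monomial, for a nontrivial partition of the strands. So it vanishes. Hence $\sum c_\sigma\hat\Psi(a^\sigma)$ is the sum of all translates of the corresponding Lie monomial in the $\hat f_{\hat p}$. It is primitive, so it lies in $\hat\Psi(\fn^-)$. These sums span the invariant Lie elements, which gives the second equality.
\end{proof}

\subsection{The functors at a vertex}
Write $P_i=R_{\alpha_i}=\C[x]$, and let $E_i,F_i$ be the corresponding functors.

\begin{Lemma}\label{lem:monic}
Suppose that $i$ carries a loop, and put $n=-(\alpha_i,\bar\Bv)\ge0$. Let $C$ be obtained from a chamber $C_0$ of dimension $\bar\Bv$ by adding a strand $p$ with label $i$ far to the left. In $e_CT_{\Bv+\alpha_i}e_C$, the element $x_p$ satisfies a monic polynomial of degree $n$, with coefficients polynomial in the other variables.
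\end{Lemma}
\begin{proof}
Write $D=C^{\{p\}}=wC'$, with $C'$ dominant and unsteady. By (R1), the algebra contains $\phi=\eu(C,D)w$ and $\phi'=w^{-1}\eu(D,C)$. Up to sign, $\phi\phi'$ is monic of degree $n+2v_i$ in $x_p$. It suffices to show that $\delta^{-1}\phi$ and $\phi'\delta^{-1}$ lie in $R$, where $\delta$ is the product of the roots $\alpha=x_p-x_{p'}$ over the other strands $p'$ with label $i$. By (R1) we are working in free $S$-modules, so we may treat one root at a time. We may also work in $R^\R$.

Let $s$ be the reflection in $\alpha$. A generic segment from $C$ to $D$ crosses its wall between two chambers $D'$ and $sD'$, which have the same subspace of $N$. By (R2), the dominant translate of $D'$ carries the corresponding Demazure operator. Composing it with two fibre classes from (R1), we see that $e_CRe_{C'}$ contains
\[
\eu(C,D')\,\frac{1-s}{\alpha}\,\eu(D',D)\,w=\frac\phi\alpha-\frac{\eu(C,D')\eu(D',sD)}{\alpha}\,sw.
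\]
The chambers $C$ and $sD$ lie on the same side of every wall involving both $p$ and $p'$. A loop $e$ at $i$ gives two walls $a_p-a_{p'}=\pm\vartheta_e$, and one of them separates $D'$ from both $C$ and $sD$. So $\eu(C,D')\eu(D',sD)$ is divisible by $\alpha\eu(C,sD)$. The second term therefore lies in $R$, by (R1), and hence so does $\alpha^{-1}\phi$. The argument for $\phi'$ is the same, with the segment reversed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:A}(2)]
We ignore gradings. Theorem \ref{th:exact} gives a $\C[x]$-linear exact sequence
\[
0\to M\circ P_i\to P_i\circ M\to F_iM\to0,
\]
natural in $M$. It holds for $M=T_\Bv$, and hence for all $M$, since $F_i$ is exact. Tensor it over $\C[x]$ with $X=\C[x^{\pm1}]/\C[x]$. Since $x$ is nilpotent on $F_iM$, we have $\operatorname{Tor}_1(F_iM,X)\cong F_iM$. We obtain an exact sequence
\[
0\to F_iM\to M\circ X\to X\circ M.
\]
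Let $M'$ be a $T_{\Bv+\alpha_i}$-module. By Lemma \ref{lem:mackey}(3), $\Hom(M',X\circ M)=0$, because $\Res_{\bar\Bv,\alpha_i}M'=0$. By the same lemma,
\[
\Hom(M',F_iM)=\Hom(M',M\circ X)=\Hom_{\C[x]\otimes T_\Bv}(E_iM',X\boxtimes M)=\Hom_{T_\Bv}(E_iM',M).
\]
This proves biadjointness.

The Mackey filtration of $E_i(P_j\circ M)$ has submodule $\delta_{ij}\,\C[x]\otimes M$ and quotient $P_j\circ E_iM$. The crossing of the two leftmost strands splits the quotient map. Passing to steadied quotients gives a natural surjection
\[
F_jE_iM\oplus\delta_{ij}\,\C[x]\otimes M\to E_iF_jM.
\]
If $i\ne j$, it is an isomorphism, because $[E_i,F_j]=0$ on $K$. If $i=j$ carries a loop, Lemma \ref{lem:monic} allows us to replace $\C[x]\otimes M$ by $\bigoplus_{k<n}x^k\otimes M$. The resulting surjection is an isomorphism, because $[E_i,F_i]=n$ on $K_\R(\cO(\Bv))$.

If $i=j$ has no loop, then $\operatorname{End}(P_i^{\circ k})$ is a nilHecke algebra, and it acts on $F_i^k$. The $\mathfrak{sl}_2$-action on $K$ is locally finite, since $E_i$ is locally nilpotent and adjoint to $F_i$ for an inner product. Together with exactness and biadjointness, these are the axioms of an $\mathfrak{sl}_2$-categorification. The required isomorphisms hold in every such categorification, by \cite[Theorem 5.27]{CR} and \cite[\S5.3]{Rou}.
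\end{proof}

\subsection{Examples}
For a cycle $c$ in the underlying graph of $\Gamma$, let $|c|$ be its length. Let $\vartheta(c)=\sum\pm\vartheta_e$, with signs recording the direction in which the edges are traversed.

\begin{Proposition}\label{prop:KM}
Suppose that $\Gamma$ has no loops. Then $\fg^\varphi=\fg_\Gamma$ if and only if $|\vartheta(c)|<|c|/2$ for every cycle $c$.
\end{Proposition}
\begin{proof}
A cuspidal module with $|\Bu|\ge2$ is supported on integral chambers with strongly connected graph. Take a directed cycle in such a graph. The arcs from root walls are acyclic, so the matter arcs in our cycle trace a nonempty closed walk in $\Gamma$. Evaluating at an integral point of $\overline C$ gives $\sum(\pm\vartheta_e-\frac12)\ge0$ along this walk. The walk decomposes into cycles and backtracks, and each backtrack contributes $-1$. So some cycle has $\vartheta(c)\ge|c|/2$.

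Conversely, suppose that $\vartheta(c)\ge|c|/2$, and let $\Bu$ be the indicator vector of the vertices of $c$. The inequalities $a_p-a_{p'}\le\pm\vartheta_e-\frac12$ around $c$ have an integral solution, whose chamber $C$ has strongly connected graph. Here $W$ is trivial, so $R_\Bu$ is non-negatively graded, and its degree zero part is spanned by the idempotents. The one-dimensional module supported on $C$ is cuspidal.
\end{proof}

\begin{Example}
Suppose that $\varphi=0$, and that $\Gamma$ has no oriented cycles other than loops. The same inequality shows that, in an integral chamber with strongly connected graph, all strands have the same label $i$ and the same integral position. So a cuspidal module has dimension vector $n\alpha_i$, and corresponds under (R3) to the constant sheaf on $N$.

Let $n\ge2$. If $i$ has at least two loops, a generic representation is simple, so this sheaf is not a summand of an induced one, and it is cuspidal. If $i$ has one loop, the sheaf is a summand of the Grothendieck-Springer sheaf, and is not cuspidal; but then $\alpha_i$ is isotropic. In both cases there is exactly one simple root $n\alpha_i$ for each $n$. Thus $\fg^\varphi$ has the Cartan matrix of the Borcherds-Bozec algebra of $\Gamma$ \cite{Boz}. There are no finite dimensional simples with $\Bv\ne0$, so $K$ is irreducible.
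\end{Example}

\begin{Example}\label{ex:notbi}
Let $\Gamma$ have two edges $1\to2$, with flavours $0$ and $1$. Take $\Bw=(1,0)$, with flavour $0$ on the new edge, and $\Bv=(1,1)$. There are two chambers which are not unsteady. Both have $a_1<-\frac12$; in $C$ we have $|a_1-a_2|<\frac12$, and in $C'$ we have $a_1-a_2>\frac12$. Each supports a one-dimensional simple module, which we call $L$ and $L'$.

Let $\gamma=(0,0)$, and let $M$ be the simple object of $\cO(0)$. Then $\ind_\gamma M=T_\Bv e_C$. Proposition \ref{prop:trees} gives $\dim e_CT_\Bv e_C=\dim e_{C'}T_\Bv e_C=1$. So $\ind_\gamma M$ has head $L$ and socle $L'$, while $\res_\gamma L'=0$. Thus $\ind_\gamma$ is not right adjoint to $\res_\gamma$.
\end{Example}

\end{document}
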